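\documentclass[a4paper,12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\E{\mathbf E}\def\ph{\varphi}
\def\Re{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{``True'' self-repelling walks and KPZ growth:\\ a duality, and the exact spectrum on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dumaz and T\'oth left open whether the \emph{true self-repelling motion (TSRM)} has a structural connection with the KPZ class. We exhibit one. The Green function of the T\'oth--Werner lattice model of the TSRM is a Markov duality function for the TASEP with a second class particle. The true self-avoiding walk with exponential bond repulsion is related in the same way to a zero range process. On a ring of length $L$ we find all nonzero eigenvalues of the T\'oth--Werner walk, and their limit on the time scale $L^{3/2}$. The limit is described by the factorizations of $1-C\xi e^{\xi^2/2}$. One coefficient of a factor is the eigenvalue of the walk, and another is the corresponding KPZ eigenvalue. As consequences we obtain the exact asymptotics of the spectral gap and an explicit cumulant generating function for the winding.
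\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The TSRM of T\'oth and Werner \cite{TW} is a continuous process which is pushed down the gradient of its own local time. In time $t$ it travels a distance of order $t^{2/3}$, its local time grows like $t^{1/3}$, and Brownian profiles are invariant. The Kardar--Parisi--Zhang (KPZ) class has the same exponents and the same invariant measures. Dumaz and T\'oth \cite{DT} computed the one-time marginals of the TSRM in terms of Airy functions. They pointed out the resemblance with KPZ and left open whether it has a deeper reason.

We give such a reason for two basic lattice models of the TSRM. The self-repelling walk plays the role of a \emph{Lax operator} for a KPZ growth process. The growth process, with the walker as its second class particle, maps harmonic functions of the walk to harmonic functions. This gives a Markov duality, and explicit eigenfunctions common to the two dynamics.

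The common structure matters most on the circle. On the line, the law of the TSRM at one time is computed from a single Brownian curve. On the circle the walker winds over its own trace, and that description is no longer available. We determine the whole relaxation spectrum in this setting, at finite size and in the scaling limit.

\subsection{Review of background and notations}

Throughout, the ring has length $L=2N\ge4$. Positions are recorded in $\Z$, so windings are remembered. Every change of a profile is repeated with period $L$.

\medskip\noindent
\emph{The T\'oth--Werner (TW) walk.} A \emph{profile} is an $L$-periodic function $\ph:\Z\to\Z$ with increments $\pm1$ and $\ph(k)\equiv k\bmod 2$. Its local minima are \emph{valleys} and its local maxima are \emph{peaks}. We write $\ph^{\uparrow k}$ for $\ph$ with the valley $k$ raised by $2$ (a \emph{brick} is laid), and $\ph^{\downarrow k}$ for $\ph$ with the peak $k$ lowered by $2$.

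A \emph{state} is a pair $(\ph,x)$ where $x$ is a valley of $\ph$. In one step the walker lays a brick at $x$. It then slides to the nearest valley of the new profile, to the right with probability $b$ and to the left otherwise. We take $b=1/2$ except in Theorem \ref{t:dual}, and write $X_n$ for the position after $n$ steps. Up to a change of coordinates, this is the toy model of \cite[Section 11]{TW} observed at its coin tosses. The scaling
\begin{equation}\label{scaling}
X/L,\qquad \ph/\sqrt L,\qquad t=2n/L^{3/2}
\end{equation}
is the normalization of \cite{TW,DT}: profiles are standard Brownian and time is area.

In the \emph{erosion process} on states, each peak is lowered at rate one, and the mark $x$ moves to the lowered peak if it is adjacent to it. The \emph{growth process} acts on pairs $(g,y)$ where $y$ is a peak of $g$. Each valley is raised at rate one, and the mark moves to the raised valley if it is adjacent to it. Both processes are the TASEP with one second class particle, represented as a marked corner \cite{FP}.

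\medskip\noindent
\emph{The true self-avoiding walk (TSAW).} Here $\ph$ is a real function on $\Z+\frac12$ with $L$-periodic increments $n_k=\ph(k+\frac12)-\ph(k-\frac12)$. Fix $\gamma>1$ and $c>0$. From $x\in\Z$ the walker jumps right at rate $1$. It jumps left at rate $c\gamma^{n_x}$, and then $\ph(x-\frac12)$ increases by one. The quantity $2\ph(e)+\lceil (x-e)/L\rceil$ increases by one at each crossing of the bond $e$ modulo $L$. Hence for $\gamma=e^{4\beta}$ and $c=\gamma^{-1/2}$ the jump chain is the TSAW with bond repulsion \cite{T}, with rate function $e^{\beta z}$ in the notation of \cite{DT}.

Put $\kappa=1-1/\gamma$. In the \emph{growing zero range process}, $\ph(k-\frac12)$ increases by one at rate $\gamma^{n_k}$. If the mark is at $k$, it then moves to $k-1$ with probability $\kappa$. In the \emph{eroding zero range process}, $\ph(k+\frac12)$ decreases by one at rate $\gamma^{n_k}$. If the mark is at $k$, it then moves to $k+1$ with probability $\kappa$. In both cases the mark is a second class particle. The sum of the growing dynamics and its mirror image is the exponential bricklayers process, which has $t^{1/3}$ fluctuations \cite{BKS}.

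\medskip\noindent
The closest earlier work is the following.
\begin{itemize}
\item On the line, convergence to the TSRM is proved in \cite{NR} for the toy model and in \cite{KP,KMMP} for the TSAW. A different link between the underlying Brownian web and KPZ, through a distance on the web, is found in \cite{VV}.
\item The TW walk is a time change of the \emph{lifted TASEP} \cite{METK}, a model of event-chain Monte Carlo. Essler and Krauth \cite{EK} derived Bethe equations for it, of which \eqref{bethe} below is a variant, and checked them numerically for small rings. They asked for an analytic description of the low-lying spectrum. Some families of solutions are followed numerically in \cite{EGK}. The clock used there differs from ours, and we make no claim about the gap for that clock.
\item We borrow several ideas from the TASEP literature: determinantal Bethe vectors \cite{S,MS}, contour integrals over Bethe roots \cite{DL}, and the Riemann surface formed by sets of roots \cite{P,GP}. The Bethe ansatz with a second class particle is in \cite{DE}. Our intertwining relations are modelled on the Lax relations of the quantum inverse scattering method \cite{KBI}.
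\end{itemize}

\subsection{Main results}

For the TW walk, let $G((\ph,x),(g,y))$ be the probability that, started from $(\ph,x)$, it ever produces the profile $g$ by laying a brick at $y$. For the TSAW, let $G((\ph,x),(g,y))$ be the expected time spent in $(g,y)$.

\begin{theorem}\label{t:dual}
(i) Consider the TW walk with any $b\in[0,1]$. Let $(\ph_t,x_t)$ be the erosion process started from $(\ph,x)$, and $(g_t,y_t)$ the growth process started from $(g,y)$. Then
\begin{equation}\label{duality}
\E\,G\big((\ph_t,x_t),(g,y)\big)=\E\,G\big((\ph,x),(g_t,y_t)\big),\qquad t\ge0 .
\end{equation}
(ii) Consider the TSAW with any $c>0$. Let $(\ph_t,x_t)$ be the growing and $(g_t,y_t)$ the eroding zero range process. Then \eqref{duality} holds with $G$ replaced by $\gamma^{\frac12\sum_{k=1}^L n_k(g)^2}G((\ph,x),(g,y))$, which is read as $0$ after an explosion.
\end{theorem}

The KPZ dynamics do not depend on $b$ or $c$. The bias of the walk is the spectral parameter of the Lax pair.

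The remaining results concern the symmetric TW walk. Identify states that differ by $\ph\mapsto\ph+2$ or $x\mapsto x+L$. On the resulting finite set, let $W_\theta$ be the transition matrix in which a step of displacement $d$ has the extra weight $e^{\theta d/L}$, where $\theta\in\C$. For $Y\in\C$ consider the equation
\begin{equation}\label{bethe}
(1-\zeta^2)^N=Y\zeta .
\end{equation}
A \emph{splitting} is a value of $Y$ together with a division of the $L$ roots, counted with multiplicity, into two lists $Q,P$ of length $N$. Put
\[
u=\prod_{\zeta\in Q}\frac{1+\zeta}2,\qquad v=\prod_{\zeta\in P}\frac{1-\zeta}2,\qquad s=\prod_{\zeta\in Q}\zeta,\qquad E=-\sum_{\zeta\in Q}\frac{1-\zeta}2 .
\]

\begin{theorem}\label{t:finite}
(i) A number $w\ne0$ is an eigenvalue of $W_\theta$ if and only if $w^L=uv$ and $e^\theta=s$ for some splitting.\\[4pt]
(ii) For each splitting with $uv\neq0$, formulas \eqref{floquet} and \eqref{Psi} below define a nonzero harmonic function of the TW walk, from which the eigenvector is obtained. This function is also an eigenfunction of the generator of the erosion process, with eigenvalue $E$.
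\end{theorem}

For $C\in\C$ put $F_C(\xi)=1-C\xi e^{\xi^2/2}$. A \emph{factorization} is a value of $C$ together with entire functions $q,p$ such that $qp=F_C$, $q\to1$ at infinity in $\Re\xi\le0$, and $p\to1$ at infinity in $\Re\xi\ge0$. As $\xi\to-\infty$,
\[
\log q(\xi)=-\frac{m_1}{\xi}-\frac{m_2}{2\xi^2}-\frac{m_3}{3\xi^3}+O(\xi^{-4}).
\]
All factorizations are listed explicitly in Section \ref{ss:WH}. Define
\begin{align*}
\Sigma(\theta)&=\{m_1:\ (C,q,p)\text{ is a factorization with }q(0)=e^\theta\},\\
\Sigma_L(\theta)&=\{\tfrac12\sqrt L\,\log (w^L):\ w\ne0\text{ is an eigenvalue of }W_\theta\},
\end{align*}
with the principal logarithm. The set $\Sigma_L(\theta)$ is the spectrum in the time units \eqref{scaling}.

\begin{theorem}\label{t:limit}
Fix $\theta\in\C$.\\[4pt]
(i) If $\lambda_L\in\Sigma_L(\theta)$ along a sequence $L\to\infty$, and $\Re\lambda_L$ is bounded below, then $\lambda_L$ is bounded and its limit points belong to $\Sigma(\theta)$.\\[4pt]
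(ii) For every factorization with $q(0)=e^\theta$ there are splittings with $s=e^\theta$, defined for all large $L$, such that
\begin{equation}\label{m1m3}
\tfrac12\sqrt L\,\log(uv)\to m_1,\qquad L^{3/2}\big(E-\tfrac14\log(uv)\big)\to-\frac{m_3}6 .
\end{equation}
(iii) The set $\Sigma(\theta)$ has finitely many points in each half-plane $\Re\lambda\ge-M$.
\end{theorem}

Thus one function $q$ encodes both the eigenvalue of the walk and that of the TASEP on the KPZ time scale. The term $\frac14\log(uv)$ removes the mean speed of the interface.

The chain $W_0$ is periodic, because the profile determines the number of bricks modulo $L$. We therefore set
\[
\mathrm{gap}_L=1-\max\{|w|:\ w\text{ is an eigenvalue of }W_0,\ w^L\ne1\}.
\]

\begin{corollary}\label{c:gap}
The constant $\mathfrak g=-\max\{\Re\lambda:\lambda\in\Sigma(0)\setminus\{0\}\}$ is positive and finite, and $L^{3/2}\mathrm{gap}_L\to2\mathfrak g$.
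\end{corollary}

\begin{corollary}\label{c:wind}
For real $\theta$ and any initial states,
\[
\lim_{L\to\infty}\lim_{n\to\infty}\frac{L^{3/2}}{2n}\log\E\, e^{\theta (X_n-X_0)/L}=\psi(\theta),
\]
where $\psi$ is given parametrically, for $C\in\R$, by
\[
\theta=\frac1{2\pi}\int_\R\arctan\big(Cye^{-y^2/2}\big)\frac{dy}y,\qquad
\psi=\frac1{4\pi}\int_\R\log\big(1+C^2y^2e^{-y^2}\big)dy .
\]
In particular $\psi''(0)=\sqrt\pi/2$, and $\psi(\theta)\sim\frac8{3\pi}|\theta|^{3/2}$ as $|\theta|\to\infty$.
\end{corollary}

\begin{remark}
These theorems concern the lattice walks and the limits of their spectra. We do not construct the continuum process on the circle, nor pass to the limit in \eqref{duality}. We also do not determine which factorization attains $\mathfrak g$.
\end{remark}

Section \ref{s:proofs} contains the proofs. Section \ref{s:app} is an Appendix with the classical facts that we use.

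\section{Proofs}\label{s:proofs}

The duality follows from an intertwining of generators (Sections \ref{ss:prelim} and \ref{ss:dual}). In Section \ref{ss:finite} we construct determinantal harmonic functions, and a degree count shows that they give the whole spectrum. The main analytic step is the bound of Section \ref{ss:bound}, which shows that slow modes can only come from $Y=O(\sqrt L)$. The limit is taken in Section \ref{ss:limit}. A coupling shows that the gap does not degenerate (Section \ref{ss:gap}), and $\psi$ is computed in Section \ref{ss:psi}.

\subsection{Preliminaries}\label{ss:prelim}

Each walk has a \emph{counter} which increases by one at every step. For the TW walk it is the number $|\ph|$ of bricks per period, counted from a reference profile. For the TSAW it is $x+2\sum_{k=1}^L\ph(k-\frac12)$. Let $\mathcal C$ be the class of functions of the state that vanish when the counter is large.

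For each walk, conditioning on the first step gives an operator $\mathcal D$ with $\mathcal DG(\cdot,\tau)=\mathbf 1_\tau$. It is written out below. We have $G(\cdot,\tau)\in\mathcal C$, and $\mathcal D$ is injective on $\mathcal C$ by downward induction on the counter.

\begin{lemma}\label{l:int}
Suppose that $H$ preserves $\mathcal C$ and that $\mathcal DH=K\mathcal D$, where $K$ has finitely many nonzero entries in each row and column. Then
\[
HG(\cdot,\tau)=\sum_{\tau'}G(\cdot,\tau')K(\tau',\tau).
\]
\end{lemma}
\begin{proof}
Both sides belong to $\mathcal C$, and $\mathcal D$ maps each of them to $K(\cdot,\tau)$.
\end{proof}

The symmetric TW chain $W_0$ is irreducible. Indeed, each state has two predecessors (possibly equal), each with weight $1/2$. So $W_0$ is doubly stochastic, and its classes are closed both forwards and backwards. Going one step back and one step forward moves the walker to an adjacent valley of the same profile. Hence a class contains all valleys of each of its profiles, and is closed under laying any brick.

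\subsection{Proof of the dualities}\label{ss:dual}

\emph{(i)} For a profile $g$ with a peak $y$, let $y_-$ and $y_+$ be the nearest valleys on the left and on the right. Put
\[
\mathcal Bf(g,y)=f(g^{\downarrow y},y),\qquad \mathcal R_\pm f(g,y)=f(g,y_\pm).
\]
Then $\mathcal D=b(\mathcal B-\mathcal R_+)+(1-b)(\mathcal B-\mathcal R_-)$. The generator of the erosion process is
\[
Hf(\ph,x)=\sum_z\big(f(\ph^{\downarrow z},x^z)-f(\ph,x)\big).
\]
Here $z$ runs over the peaks in one period, and $x^z=z$ if $z$ is adjacent to $x$, while $x^z=x$ otherwise. Call $z\in\{y-1,y+1\}$ \emph{new} if it is a peak of $g^{\downarrow y}$, and define
\[
KU(g,y)=\sum_{z\ne y}\big(U(g^{\downarrow z},y)-U(g,y)\big)+\sum_{z\text{ new}}U(g^{\downarrow y},z)-U(g,y),
\]
where the first sum is over the other peaks of $g$ in one period.

Let $U=(\mathcal B-\mathcal R_+)f$. We claim that
\[
Hf(g^{\downarrow y},y)-Hf(g,y_+)=KU(g,y).
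\]
The peaks of $g^{\downarrow y}$ are the peaks $z\ne y$ of $g$ and the new peaks. We collect the terms on the left.
\begin{itemize}
\item A peak $z\ne y$ is not adjacent to $y$, and $y_+^z$ is the nearest valley to the right of $y$ in $g^{\downarrow z}$. Its terms give $U(g^{\downarrow z},y)-U(g,y)$.
\item If $y-1$ is new, it gives $\mathcal Bf(g^{\downarrow y},y-1)-f(g^{\downarrow y},y)=U(g^{\downarrow y},y-1)$.
\item If $y+1$ is new, then $y_+^y=y_+$. The peak $y+1$ of $g^{\downarrow y}$ and the peak $y$ of $g$ together give $U(g^{\downarrow y},y+1)-U(g,y)$.
\item If $y+1$ is not new, then $y_+=y+1$ and $y_+^y=y$. The peak $y$ of $g$ gives $-U(g,y)$.
\end{itemize}
This proves the claim. The operator $K$ is symmetric under reflection, so the same holds for $\mathcal R_-$. Hence $\mathcal DH=K\mathcal D$.

The transpose of $K$ raises each valley at rate one, and moves the mark to it if the mark is adjacent. Its diagonal entry is minus the number of peaks, which equals minus the number of valleys. So it is the generator of the growth process. The generators and $G$ are bounded, so Lemma \ref{l:int} can be exponentiated. This gives \eqref{duality}.

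\medskip\noindent
\emph{(ii)} Write $f_y=f(\cdot,y)$. Let $T_k$ be multiplication by $\gamma^{n_k}$, and let $Z_k$ raise $\ph(k+\frac12)$ by one in the argument. Then $Z_kT_k=\gamma T_kZ_k$ and $Z_{k-1}T_k=\gamma^{-1}T_kZ_{k-1}$, and all other pairs commute. Minus the generator of the TSAW is $\mathcal D=cV-D$, where
\[
(Df)_y=f_{y+1}-f_y,\qquad (Vf)_y=T_y(f_y-Z_{y-1}f_{y-1}).
\]
The growing process has generator $H=H_0+J$, where
\[
H_0=\sum_{k=1}^LT_k(Z_{k-1}-1),\qquad (Jf)_y=\kappa T_yZ_{y-1}(f_{y-1}-f_y).
\]
Define
\[
(KU)_y=H_0U_y-\kappa T_{y+1}Z_yU_y+\kappa T_yZ_{y-1}U_{y-1}.
\]
The identity $DH=KD$ is immediate. For $V$ we use
\begin{align*}
[H_0,T_y]&=-\kappa T_y^2Z_{y-1}+\kappa T_{y+1}Z_yT_y,\\
[H_0,Z_{y-1}]&=\kappa T_y(Z_{y-1}-1)Z_{y-1}-\kappa Z_{y-1}T_{y-1}(Z_{y-2}-1).
\end{align*}
These relations, and the definition of $J$, give
\begin{align*}
H_0(Vf)_y-(VH_0f)_y&=T_y(Jf)_y+\kappa T_{y+1}Z_y(Vf)_y+\kappa T_yZ_{y-1}T_{y-1}(Z_{y-2}-1)f_{y-1},\\
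(VJf)_y&=T_y(Jf)_y-\kappa T_yZ_{y-1}T_{y-1}Z_{y-2}(f_{y-2}-f_{y-1}).
\end{align*}
Subtracting the first line from the second gives $VH=KV$. Hence $\mathcal DH=K\mathcal D$.

Put $\mu(g)=\gamma^{-\frac12\sum n_k(g)^2}$. If $g'$ is $g$ lowered by one at $k+\frac12$, then
\[
\gamma^{n_{k+1}(g')}\mu(g')/\mu(g)=\gamma^{n_k(g)}.
\]
Therefore $K(\tau',\tau)\mu(\tau')/\mu(\tau)$ is the entry $(\tau,\tau')$ of the generator of the eroding process. Lemma \ref{l:int} is then the duality for $G/\mu$ at the level of generators.

The function $G$ vanishes unless the first profile lies below the second. We may thus kill both processes when they leave the set of profiles between the initial $\ph$ and $g$. Only finitely many states remain, and the identity can be exponentiated. \qed

\subsection{Computation of the spectrum}\label{ss:finite}

\emph{A linear system.} Extend a function $f$ of the state to all $j\in\Z$ as follows. If $k\le j<k'$, where $k,k'$ are consecutive peaks, let $f_j(\ph)$ be the value of $f$ at the valley between them. Harmonic functions then correspond exactly to the solutions of
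\begin{equation}\label{harm}
f_{j+1}(\ph)=\begin{cases}2f_j(\ph^{\downarrow (j+1)})-f_j(\ph)&\text{if $j+1$ is a peak,}\\ f_j(\ph)&\text{otherwise.}\end{cases}
\end{equation}
A function of the form $w^{|\ph|}e^{-\theta x/L}f$ is an eigenvector of $W_\theta$ with eigenvalue $w$ exactly when $f\ne0$ is harmonic and
\[
f(\ph+2,x)=w^{-L}f(\ph,x),\qquad f(\ph,x+L)=e^\theta f(\ph,x).
\]
The two shifts $(\ph,x)\mapsto(\ph(\cdot-1)\pm1,x+1)$ commute and preserve the finite-dimensional space of such $f$. So this space, if nonzero, contains a common eigenvector of the shifts:
\begin{equation}\label{floquet}
f_j(\ph)=u^{(j-\ph(j))/2}\,v^{-(j+\ph(j))/2}\,\Psi(\eta).
\end{equation}
Here $\eta$ is the word of increments of $\ph$ on $[j,j+L]$. For the moment $u,v$ are just nonzero numbers, with $uv=w^L$ and $(u/v)^N=e^\theta$.

Let $\eta'$ be $\eta$ with its first letter moved to the end, and $\eta^\flat$ be $\eta$ with its first two letters exchanged. Then \eqref{harm} becomes
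\begin{equation}\label{pencil}
\begin{aligned}
u\Psi(\eta')&=\Psi(\eta)&&\text{if }\eta=(-,\dots),\\
\Psi(\eta')&=v\Psi(\eta)&&\text{if }\eta=(+,+,\dots),\\
\Psi(\eta')&=v\big(2\Psi(\eta^\flat)-\Psi(\eta)\big)&&\text{if }\eta=(+,-,\dots).
\end{aligned}
\end{equation}
The determinant $\Delta(u,v)$ of this system has degree at most $\nu=\frac12\binom LN$ in each variable. It is not identically zero: $\Delta(2,2)=0$ would give an eigenvalue of $W_0$ with $w^L=4$. At $u=v=1$ the solution space has dimension one, by irreducibility.

\medskip\noindent
\emph{Solutions.} Take a splitting with $Y\ne0$, and let $u,v$ be its products. Write $z=(1+\zeta)/2$ and $a=(1-\zeta)/2$, with an index $l=1,\dots,N$ for the roots in $Q$. Let $d_i$ be the number of minus signs before the $i$-th plus sign of $\eta$. Define the symmetric polynomial
\begin{equation}\label{Psi}
\Psi(\eta)=\det\big[a_l^{i-1}z_l^{d_i}\big]_{i,l}\Big/\det\big[a_l^{i-1}\big]_{i,l}.
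\end{equation}
Put $\tilde Y=4^{-N}Y$, so that $(az)^N=\tilde Y\zeta$ at each root. Evaluating the polynomial of \eqref{bethe} at $\pm1$ and $0$ gives the products over all $L$ roots:
\begin{equation}\label{prods}
\prod a=(-1)^{N-1}\tilde Y,\qquad\prod z=(-1)^N\tilde Y,\qquad\prod\zeta=(-1)^N .
\end{equation}
In particular $v\prod_Qa=(-1)^{N-1}\tilde Y$. Multiplying $(az)^N=\tilde Y\zeta$ over $Q$ then gives $(u/v)^N=s$.

The first line of \eqref{pencil} holds because every $d_i$ decreases by one. Suppose that $\eta$ starts with a plus sign. The rows of $\Psi(\eta')\prod_Qa$ are
\[
az^{d_2},\ \dots,\ a^{N-1}z^{d_N},\ a^Nz^N=\tilde Y\zeta .
\]
Move the last row to the top. This shows that $\Psi(\eta')/v$ is $\Psi(\eta)$ with its first row $1$ replaced by $\zeta$. If $d_2=0$, use $\zeta=1-2a$ to get the second line of \eqref{pencil}. If $d_2\geq1$, use $\zeta=2z-1$ to get the third.

For $Y=0$ the only splitting with $uv\ne0$ has $Q=(1,\dots,1)$. There $u=v=s=1$ and $\Psi\equiv1$.

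Let $\eta$ have its last $r$ numbers $d_i$ equal to $1$ and the others equal to $0$. Expanding $z=1-a$ gives
\[
\Psi(\eta)=\sum_{k=0}^r(-1)^ke_k(a_1,\dots,a_N),
\]
where $e_k$ are the elementary symmetric polynomials. So $\Psi\ne0$, and $\Psi$ determines the splitting even when it is known only up to a scalar.

Next, multiply one row of \eqref{Psi} by $z-1$ and sum over the rows. This multiplies $\Psi$ by $E$. Suppose that $j$ is a valley, so that $\eta$ ends with a minus sign. If the $i$-th plus is followed by a plus, the new row is minus the next row, and it contributes zero. Otherwise it contributes the change of $\Psi$ when that peak is lowered. Thus
\[
\sum_k\big(f_j(\ph^{\downarrow k})-f_j(\ph)\big)=Ef_j(\ph),
\]
where $k$ runs over the peaks. Since $f_j(\ph^{\downarrow k})=f(\ph^{\downarrow k},j^k)$, this says $Hf=Ef$. We have proved (ii) and the ``if'' part of (i).

\medskip\noindent
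\emph{Completeness.} Consider the monodromy of the roots of \eqref{bethe} over the $Y$-sphere. It is transitive, since $Y$ is a rational function of $\zeta$. Around $Y=\infty$ it is an $(L-1)$-cycle. The function $Y(\zeta)$ has simple critical points at $\zeta^2=-1/(L-1)$, with distinct nonzero critical values, and each gives a transposition. So the monodromy group is the full symmetric group (Section \ref{ss:two}). Hence the splittings form a connected compact Riemann surface $\mathcal S$ over the $Y$-sphere.

The function $u$ is finite over finite $Y$ and infinite over $Y=\infty$. By \eqref{prods}, its product over all splittings with a given $Y$ is $\pm\tilde Y^\nu$. Thus $u$ has degree $\nu$ on $\mathcal S$, and so does $v$.

The image of $(u,v)$ is an irreducible curve contained in $\{\Delta=0\}$, and it passes through $(1,1)$. The solution space of \eqref{pencil} has dimension one at that point, hence at all but finitely many points of the curve. Since $\Psi$ determines the splitting, the map $(u,v)$ is generically injective.

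The irreducible polynomial of the curve therefore has degree $\nu$ in each variable. It divides $\Delta$, so it equals $\Delta$ up to a constant. Every zero of $\Delta$ in $(\C^*)^2$ thus comes from a point of $\mathcal S$, necessarily over a finite $Y$. \qed

\subsection{An a priori bound}\label{ss:bound}

Write $C=Y/\sqrt L$ and $\xi=\sqrt L\,\zeta$. The rescaled roots of \eqref{bethe} are the zeros of
\[
F_{L,C}(\xi)=1-C\xi(1-\xi^2/L)^{-N}.
\]
A splitting gives $F_{L,C}=q_Lp_L$, where
\[
q_L=\prod_{\zeta'\in Q}\frac{\zeta-\zeta'}{\zeta-1},\qquad p_L=\prod_{\zeta'\in P}\frac{\zeta-\zeta'}{\zeta+1}.
\]
As functions of $\xi$, these satisfy
\begin{equation}\label{values}
q_L(0)=s,\quad q_L(-\sqrt L)=u,\quad p_L(\sqrt L)=v,\quad \lim_{\xi\to\infty}\xi\log q_L=-2\sqrt L\,E .
\end{equation}
Call a root \emph{misplaced} if it lies in $Q$ with $\Re\zeta\le0$, or in $P$ with $\Re\zeta\ge0$.

\begin{lemma}\label{l:bound}
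For every $M$ there is $C_0$ such that the following holds for large $L$. If a splitting satisfies $\big|\log|s|\big|\le M$ and $|uv|\ge e^{-M/\sqrt L}$, then $|C|\le C_0$, and every misplaced root has $|\xi|\le C_0$.
\end{lemma}

\begin{proof}
Implicit constants depend only on $M$. Put
\[
\rho(\zeta)=\log\Big|\frac{1+\zeta}{1-\zeta}\Big|,\qquad A(y)=|Y|\,y\,(1+y^2)^{-N}.
\]
Each factor of $|uv|$ equals $\frac12\max|1\pm\zeta|$, multiplied by $e^{-|\rho|}$ if the root is misplaced. Summing the Poisson formula \eqref{poisson} over all roots gives
\begin{equation}\label{budget}
\sum_{\text{misplaced}}|\rho(\zeta)|\le\frac M{\sqrt L}+\frac2\pi\int_0^\infty\log(1+A(y))\frac{dy}{1+y^2}.
\end{equation}
We also have
\begin{equation}\label{cosh}
\cosh\rho(\zeta)=(1+|\zeta|^2)/|1-\zeta^2| .
\end{equation}
Suppose that $|C|$ is large. By a small perturbation, and replacing $M$ by $M+1$, we may assume that $\Re Y\ne0$.

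\smallskip
\emph{Step 1: location of the roots.} The function $\log A$ is concave in $\log y$. Hence $A>1$ exactly on an interval $(r_0,r)$, with $1<|Y|r_0<2$ and $r>L^{-1/2}$. Put
\[
T=\log(|Y|r)=N\log(1+r^2).
\]
Then $T>\log|C|$ and $Nr^2\ge T$. By Rouch\'e's theorem there is one root $\zeta_0$ with $|\zeta_0|\le r_0$, and all the other roots have $|\zeta|\ge r$. We call the latter \emph{outer}. From \eqref{bethe}, $|\zeta_0|$ is comparable to $1/|Y|$, so
\[
\log(r/|\zeta_0|)=T+O(1).
\]
One of $Q,P$ consists of outer roots only, and by \eqref{prods} its product has modulus $|s|^{\pm1}$. Hence $r\le1+o(1)$ as $L\to\infty$. Write $r=\tan\vartheta$, so that $\vartheta\le\pi/4+o(1)$.

\smallskip
\emph{Step 2: the cost of an outer root.} For an outer root put $\omega=\log(|\zeta|/r)\ge0$. Equation \eqref{bethe} gives $|1-\zeta^2|=(1+r^2)e^{\omega/N}$, and hence $|\zeta|^2\le3+o(1)$. By \eqref{cosh},
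\[
\frac{\rho^2}2\ge\log\cosh\rho=k(\omega)-\frac\omega N,\qquad k(\omega)=\log\frac{1+r^2e^{2\omega}}{1+r^2}.
\]
Here $k(0)=0$ and $k'(0)=2r^2/(1+r^2)\ge1/N$. Moreover $k''=(2t/(1+t^2))^2$ with $t=re^\omega$. For $r\le t\le\sqrt3+o(1)$ we have $2t/(1+t^2)\ge0.86\sin2\vartheta$. Therefore
\begin{equation}\label{cost}
|\rho|\ge0.86\,\omega\sin2\vartheta .
\end{equation}

\emph{Step 3: the total cost.} For $y=\tan\vartheta'\le r$ we have $A(y)\le\exp(T-N\vartheta'^2)$, and this exponent is nonnegative. Also $T=-2N\log\cos\vartheta\le1.13N\vartheta^2$. So the part of the integral in \eqref{budget} over $(0,r)$ is at most
\[
\vartheta(\log2+T-N\vartheta^2/3)\le\vartheta(0.71T+\log2).
\]
The part over $(r,\infty)$ is at most $\int_r^\infty A(y)(1+y^2)^{-1}dy=1/(2Nr)=O(\vartheta)$. Likewise $M/\sqrt L=O(\vartheta)$. Since $2\vartheta/\sin2\vartheta\le\pi/2+o(1)$, \eqref{budget} and \eqref{cost} give
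\begin{equation}\label{total}
\sum_{\text{misplaced outer}}\omega\le0.42\,T+O(1).
\end{equation}

\emph{Step 4: the value of $s$.} As $Y$ moves along its ray from $0$, no root meets the imaginary axis. So there are $N$ roots on each side of it. Let $s^\circ$ belong to the splitting with no misplaced root, and put $\Phi(y)=iYy(1+y^2)^{-N}$. Formula \eqref{WH} on the imaginary axis gives
\[
\log|s^\circ|=-\frac1{2\pi}\int_0^\infty\arg\frac{1+\Phi(y)}{1-\Phi(y)}\,\frac{dy}y .
\]
The argument has constant sign, and its modulus is $\pi\mathbf 1_{\{A>1\}}+O(e^{-|\log A|})$. As a function of $\log y$, the slope of $\log A$ is at least $1/2$ in modulus outside an interval of bounded length. So the error term has a bounded integral, and
\begin{equation}\label{scan}
\big|\log|s^\circ|\big|=\tfrac12\log(r/r_0)+O(1)=T/2+O(1).
\end{equation}

Our splitting has equally many misplaced roots on the two sides. Hence
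\[
\log|s|=\log|s^\circ|+\sum_{\text{misplaced}}\pm\log(|\zeta|/r).
\]
The root $\zeta_0$ contributes either $0$ or $\pm T+O(1)$. In each case \eqref{total} and \eqref{scan} give $\big|\log|s|\big|\ge0.08\,T-O(1)$. So $T$ is bounded, and therefore $|C|$ is bounded.

\smallskip
\emph{Step 5: misplaced roots.} The last term of \eqref{budget} is at most $|Y|/(\pi N)$, which is now $O(L^{-1/2})$. So a misplaced root has $(\cosh\rho)^N=O(1)$. By \eqref{cosh} and \eqref{bethe},
\[
1+|\xi|^2/2\le(1+|\zeta|^2)^N=|C|\,|\xi|\,(\cosh\rho)^N .
\]
This bounds $|\xi|$.
\end{proof}

\subsection{Computation of the scaling limit}\label{ss:limit}

\emph{Proof of Theorem \ref{t:limit}(i).} By Theorem \ref{t:finite}, $\lambda_L$ comes from a splitting with $s=e^\theta$. By Lemma \ref{l:bound} we may assume, along a subsequence, that its parameter $C_L$ converges to some $C$. Choose an admissible contour $\Gamma$ for $F_C$ (Section \ref{ss:WH}).

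The functions $F_{L,C_L}$ converge locally uniformly to $F_C$. On $\Gamma$ they are $1+O(|\xi|^{-5})$, uniformly in large $L$. So $\Gamma$ is also admissible for them.

Let $\alpha_i$ be the zeros of $q_L$ to the left of $\Gamma$, and $\beta_i$ the zeros of $p_L$ to its right. By Lemma \ref{l:bound} they stay in a fixed disc. Along a further subsequence their number is constant, and they converge to zeros of $F_C$, with multiplicities respected. The limits define a factorization through \eqref{WH}, and $q(0)=\lim q_L(0)=e^\theta$.

From \eqref{values} and \eqref{WH},
\begin{equation}\label{exact}
\begin{aligned}
\tfrac12\sqrt L\log(uv)&=\frac1{2\pi i}\int_\Gamma\frac{\log F_{L,C_L}(\xi)}{1-\xi^2/L}\,d\xi+\sqrt L\sum_i\Big(\operatorname{artanh}\frac{\alpha_i}{\sqrt L}-\operatorname{artanh}\frac{\beta_i}{\sqrt L}\Big),\\
2\sqrt L\,E&=\frac1{2\pi i}\int_\Gamma\log F_{L,C_L}(\xi)\,d\xi+\sum_i(\alpha_i-\beta_i).
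\end{aligned}
\end{equation}
By dominated convergence and \eqref{mj}, the first line tends to $m_1$. In particular the logarithm in it is the principal one for large $L$. The difference of the two lines, multiplied by $L$, tends to $m_3/3$. This proves \eqref{m1m3} along the subsequence, and hence (i).

\medskip\noindent
\emph{Proof of (ii).} We deform the given factorization with a local parameter $t$. If all its $\alpha_i,\beta_i$ are simple zeros of $F_C$, take $t=C$. Otherwise one of them is the unique double zero. In that case let $t$ be the position of this zero, so that $C=e^{-t^2/2}/t$. In both cases $C$ and all the $\alpha_i,\beta_i$ are holomorphic in $t$. Call the resulting factor $q_t$.

The same construction applies to $F_{L,C}$, with $C=(1-t^2/L)^N/t$ in the second case. It gives splittings with $s_L(t)\to q_t(0)$ locally uniformly. If $q_t(0)$ is not constant, Hurwitz's theorem gives parameters $t_L$ with $s_L(t_L)=e^\theta$ that converge to the given one. Then \eqref{exact} yields \eqref{m1m3}.

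To see that $q_t(0)$ is not constant, take a nearby $C$ with $\Re C\ne0$, and continue analytically along its ray to infinity. The zeros stay simple and off the imaginary axis, which we now use as the contour. For each zero, $\xi^2/2+\log\xi+\log C$ stays constant and $\arg\xi$ stays bounded. Hence each zero is either the unique small zero $\xi\sim1/C$, or satisfies $|\xi|^2\sim2\log|C|$.

The computation that gave \eqref{scan} shows that the integral in \eqref{WH} contributes $\pm\frac12\log|C|+O(\log\log|C|)$ to $\log|q(0)|$. The small zero contributes $0$ or $\pm\log|C|+O(1)$. The finitely many other zeros contribute $O(\log\log|C|)$. So $\big|\log|q(0)|\big|\to\infty$.

\medskip\noindent
\emph{Proof of (iii).} By the proof of (ii), each factorization with $q(0)=e^\theta$ and $\Re m_1\ge-M$ is a limit of splittings to which Lemma \ref{l:bound} applies. So $C$ and the misplaced zeros are bounded uniformly over these factorizations. Infinitely many of them would accumulate inside one of the local families above. This is impossible, since $q_t(0)$ is not constant. \qed

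\subsection{Computation of the gap}\label{ss:gap}

\begin{lemma}\label{l:couple}
There is $c_0>0$ such that the following holds for large $L$. If $f$ is harmonic and not constant, $f(\ph,x+L)=f(\ph,x)$ and $f(\ph+2,x)=S^{-1}f(\ph,x)$, then $|S|\le1-c_0/\sqrt L$.
\end{lemma}

\begin{proof}
\emph{Step 1: a Ray--Knight description.} This is the description of \cite[Section 11]{TW}, adapted to a general profile. Label each brick by its top $(k,h)$, and attach a fair coin to each label.

Run the walk from $(\ph,x)$ on an interval $[a,a+L]$. An end column counts as a valley when its neighbour is higher, and from there the walker turns inwards. This walk eventually lays every brick. It agrees with the walk on the ring until it reaches an end column.

Let $g$ be the profile just after the brick $(y,h)$ is laid, with $y$ interior. Then $g(y\pm1)=h-1$. For interior $k>y$ we claim:
\begin{itemize}
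\item[(a)] if $g(k)>\ph(k)$, then $g(k+1)-g(k)$ is $+1$ if the coin at $(k,g(k))$ says right, and $-1$ otherwise;
\item[(b)] if $g(k)=\ph(k)$ and $k>x$, then $g=\ph$ to the right of $k$.
\end{itemize}
While column $k$ keeps its height, each neighbour can only change from low to high. Sliding over $k$ to the right requires $k-1$ high and $k+1$ low. Sliding over it to the left requires the opposite. So the walker cannot do both without laying a brick at $k$. It ends to the left of $k$, which gives (b).

For (a), consider the last brick laid at $k$. If its coin says right, the walker must later slide left over $k$, so $k+1$ is high. If it says left, the walker does not visit the right of $k$ again, so $k+1$ stays low.

The mirror statements hold for $k<y$. Let $\pi$ be the two-sided path from $(y,h)$ that first steps down on each side and then reads the coins by rule (a) and its mirror image. After these first steps it is a simple random walk on each side. If $\pi>\ph$ between $x$ and $y$ inclusive, then on each side $g$ follows $\pi$ until $\pi$ meets $\ph$, and equals $\ph$ beyond that point.

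\smallskip
\emph{Step 2: two moves.} Put $\delta=\lfloor L/20\rfloor$ and $R=\lfloor\sqrt L\rfloor$. Let $m\ge\max\ph$, and choose $h\in\{m+2R,m+2R+1\}$ with the parity of $y$. Each move uses fresh coins. By Donsker's theorem, the events below have probability bounded below, uniformly in large $L$ and in the positions involved.

\emph{Escape from $a$.} Suppose $|x-a|<\delta$. Use the interval $[a-N,a+N]$ and $y=a$, and require $m<\pi<m+4R$ on $[a-2\delta,a+2\delta]$. Then the walker leaves $(a-\delta,a+\delta)$ while the profile is still below $m+4R$. A slide has length at most $N$, so the walker lands at distance at least $\delta$ from $a$ modulo $L$.

\emph{Refill with cut $a$ and target $y$.} Suppose $\ph(a)\ge m-5R$, and $x,y\in I=[a+\delta,a+L-\delta]$. Require that $\pi>m$ on $I$, that $\pi<m+4R$ on $[a,a+L]$, and that $\pi<m-5R-1$ at $a+1$ and at $a+L-1$. Then $\pi$ meets $\ph$ within distance $\delta$ of each end. So the ring walk lays $(y,h)$ without touching the cut. The new profile equals $\pi$ on $I$, and elsewhere it is determined by $\pi$ and by $\ph$ within distance $\delta$ of $a$.

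\smallskip
\emph{Step 3: coupling.} Take two states whose maxima lie in $[m-2,m]$ and are attained at $a$ and $a'$. Exchanging the states if necessary, choose representatives with $a+N\le a'\le a+L$. First let the two walks escape from $a$ and $a'$, where needed.

Put $y=a+2\delta$ and $a''=a+4\delta$. Refill with target $y$ and with $m+4R$ in place of $m$, using the intervals $[a,a+L]$ and $[a'-L,a']$. Give the two paths $\pi$ the same increments on $[y,a''+\delta]$, and independent increments elsewhere. With probability bounded below, both moves succeed. The two profiles then agree on $[a''-\delta,a''+\delta]$, and both walkers are within $4R$ of $y$.

Refill once more on $[a''-L,a'']$, with target $y$, with $m+8R$ in place of $m$, and with the same coins for both walks. On success the two walks reach the same state, and its profile is below $m+12R$. The whole coupling succeeds with probability at least some $c_1>0$.

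The maximum of the profile increases by at most one per step. Stop each walk when its maximum reaches $m+14R$, which is a bounded stopping time. Let $\operatorname{osc}(m)$ be the diameter of the set of values of $f$ on the states with maximum in $[m-2,m]$. Optional stopping gives
\[
\operatorname{osc}(m)\le(1-c_1)\operatorname{osc}(m+14R)=(1-c_1)|S|^{-7R}\operatorname{osc}(m).
\]
Since $f$ is not constant, $\operatorname{osc}(m)>0$. Hence $|S|^{7R}\le1-c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:gap}]
By Lemma \ref{l:couple}, every nonzero point of $\Sigma_L(0)$ has real part at most $-c_0/2$. By Theorem \ref{t:limit}, the limit points of $\Sigma_L(0)\setminus\{0\}$ are therefore exactly the points of $\Sigma(0)\setminus\{0\}$. Since $|w|=\exp(2L^{-3/2}\Re\lambda)$, it remains to show that this set is not empty.

Take $C>0$ and the imaginary axis as the contour. Use in \eqref{WH} a pair $\alpha,\bar\alpha$ of non-real zeros on the left and a pair $\beta,\bar\beta$ on the right. Then
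\[
q(0)=\frac{|\alpha|^2}{|\beta|^2}\exp\Big(-\frac1{2\pi}\int_\R\arctan\big(Cye^{-y^2/2}\big)\frac{dy}y\Big).
\]
At $C=1$, choose $\alpha$ so large that $q(0)>1$. Now let $C\to\infty$. The small zero is real, so $|\alpha|/|\beta|\to1$, and hence $q(0)\to0$. Thus $q(0)=1$ for some $C>0$.

The approximating splittings have $Y\ne0$. Their harmonic functions are not constant, because $\Psi$ determines the splitting. Lemma \ref{l:couple} now gives $\Re m_1\le-c_0/2$.
\end{proof}

\subsection{Computation of $\psi$}\label{ss:psi}

For real $Y$ take the splitting with no misplaced root. By \eqref{values} and \eqref{WH},
\begin{equation}\label{finiteL}
\begin{aligned}
\theta:=\log s&=-\frac1{2\pi}\int_\R\arctan\frac{Yy}{(1+y^2)^N}\,\frac{dy}y,\\
\log(uv)&=\frac1{2\pi}\int_\R\log\Big(1+\frac{Y^2y^2}{(1+y^2)^L}\Big)\frac{dy}{1+y^2}.
\end{aligned}
\end{equation}
The map $Y\mapsto\theta$ is a real-analytic diffeomorphism of $\R$. By Theorem \ref{t:finite}, $w=(uv)^{1/L}$ is an eigenvalue of $W_\theta$, and it equals $1$ at $\theta=0$. Since $1$ is a simple eigenvalue of $W_0$, the number $w$ is the Perron root of $W_\theta$ for small $\theta$. Both are analytic in $\theta$, so they agree for all real $\theta$. Therefore
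\[
\lim_{n\to\infty}\frac1n\log\E\,e^{\theta (X_n-X_0)/L}=\frac1L\log(uv).
\]
In \eqref{finiteL}, put $Y=-C\sqrt L$ and replace $y$ by $y/\sqrt L$. Dominated convergence and the monotonicity of $\theta$ in $C$ give the formulas of Corollary \ref{c:wind}.

As $C\to0$ we have $\theta\sim C/\sqrt{2\pi}$ and $\psi\sim C^2/(8\sqrt\pi)$. As $C\to\infty$ we have $\theta\sim\frac12\log C$ and $\psi\sim(2\log C)^{3/2}/(3\pi)$. The remaining assertions follow. \qed

\begin{remark}
Expanding \eqref{finiteL} gives the exact diffusion constant at every size, in terms of the Beta function:
\[
\lim_{n\to\infty}\frac{\operatorname{Var}X_n}n=4\pi L\,\frac{\mathrm B(\frac32,L-\frac12)}{\mathrm B(\frac12,N-\frac12)^2}.
\]
For $L=4$ this equals $5/2$. That value can be checked directly, since the steps are then alternately $\pm1$ and $\pm2$, with independent signs.
\end{remark}

\section{Appendix}\label{s:app}

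\subsection{Wiener--Hopf factorization}\label{ss:WH}

For $C\ne0$, the zeros of $F_C$ solve $\xi^2/2+\log\xi+\log C\in2\pi i\Z$. There are infinitely many on each side of the imaginary axis, and finitely many in each vertical strip. Zeros on the imaginary axis occur only for purely imaginary $C$. There is at most one multiple zero, and it is a double zero at $i$ or $-i$.

Let $F$ be $F_C$ or $F_{L,C}$. Consider a simple contour $\Gamma$, oriented upwards, which coincides with the imaginary axis outside a bounded set and has the origin on its left. We call it \emph{admissible} if $F$ has no zero on $\Gamma$ and its argument has zero total increment along $\Gamma$. For $F_{L,C}$ we also require the poles $\pm\sqrt L$ to be on their natural sides. Then $\log F$ has a branch on $\Gamma$ that vanishes at both ends.

An admissible contour for $F_C$ always exists, since bending $\Gamma$ around a simple zero changes the increment by $2\pi$. If $\Re C\ne0$, the imaginary axis itself may be used, because $\log F(0)=0$.

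Put
\[
I(\xi)=\frac1{2\pi i}\int_\Gamma\frac{\log F(\omega)}{\omega-\xi}\,d\omega .
\]
Define $q^\circ=e^{I}$ to the left of $\Gamma$ and $p^\circ=e^{-I}$ to its right. By the Plemelj formula, these functions continue across $\Gamma$ and satisfy $q^\circ p^\circ=F$; see \cite{No}.

For any factorization $(q,p)$, or for the pair $(q_L,p_L)$ of a splitting, the function $q/q^\circ=p^\circ/p$ is meromorphic and tends to $1$ at infinity. It is therefore rational, and
\begin{equation}\label{WH}
q(\xi)=q^\circ(\xi)\prod_{i=1}^k\frac{\xi-\alpha_i}{\xi-\beta_i},\qquad
p(\xi)=p^\circ(\xi)\prod_{i=1}^k\frac{\xi-\beta_i}{\xi-\alpha_i}.
\end{equation}
Here the $\alpha_i$ are the zeros of $q$ to the left of $\Gamma$, and the $\beta_i$ are the zeros of $p$ to its right. Conversely, any $k$ zeros of $F$ on the left and any $k$ on the right, chosen within their multiplicities, give such a pair. For $F=F_C$, expanding \eqref{WH} gives
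\begin{equation}\label{mj}
m_j=\frac j{2\pi i}\int_\Gamma\omega^{j-1}\log F_C(\omega)\,d\omega+\sum_{i=1}^k(\alpha_i^j-\beta_i^j).
\end{equation}

\subsection{Two elementary facts}\label{ss:two}

The Poisson formula for a half-plane gives, for every $\zeta\in\C$,
\begin{equation}\label{poisson}
\log\max(|1+\zeta|,|1-\zeta|)=\frac1\pi\int_\R\log|iy-\zeta|\,\frac{dy}{1+y^2}.
\end{equation}
In particular $\frac1\pi\int_\R\log(1+y^2)\frac{dy}{1+y^2}=2\log2$.

A transitive permutation group on $L$ points that contains an $(L-1)$-cycle is doubly transitive. If it also contains a transposition, then it contains all transpositions, so it is the full symmetric group.

\end{document}
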